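# Robust superfluidity in quantum lattice models with a sign problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the superfluid is a stable phase of quantum matter. To the quantum rotor model, deep in its ordered regime, we add an arbitrary weak local perturbation that conserves charge and respects time reversal. The perturbation may be disordered and frustrated, and may have a sign problem. In $d\ge2$ dimensions every ground state retains long-range order, uniformly in the system size. In $d\ge3$ so does every sufficiently cold Gibbs state. It follows that, among finite-range spin Hamiltonians with these two symmetries, there is an open set on which U(1) is spontaneously broken. The proof uses neither reflection positivity nor a positive path integral. It rests on a Newton iteration that absorbs signed weights into a convex action, and that converges because conditional expectations in a massless field are hypercontractive.

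***Introduction.***— The simplest quantum system that breaks a continuous symmetry is an array of Josephson junctions. Each site of $\Lambda=\{1,\dots,L\}^d$ carries an integer charge $n_x$ and a conjugate phase $\theta_x$, and

$$H_0=\frac1{2g}\sum_x n_x^2-g\sum_{\langle xy\rangle}\cos(\theta_x-\theta_y).\tag{1}$$

At large $g$ the phases align over arbitrarily long distances. To call this superfluid a phase of matter, one must know that the order survives when $H_0$ is replaced by a generic nearby Hamiltonian.

For large classes of gapped systems such stability is a theorem [1,2]. Yin and Lucas [3] recently proved it for gapless magnets that break a finite group, using a quantum Peierls condition, and left the superfluid as an open problem. An energy barrier does not suffice there. A slow twist of the phase across a region of size $R$ costs $R^{d-2}$, while a perturbation of size $\epsilon$ can change the energy of the twist by $\epsilon R^{d-1}$.

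Known proofs of continuous symmetry breaking in quantum systems use special structure. Reflection positivity [4–6], which applies to (1) on a torus [7], is destroyed by almost every perturbation. Methods that avoid it [8–10] treat classical models. A renormalization program for lattice bosons with complex action controls a small-field part of the flow [11]. In 2026, condensation was proved for the dilute hard-sphere gas [12], and Néel order for the half-filled Hubbard model, also with weakly inhomogeneous hopping [13]. Both models have positive path representations, which a generic perturbation also destroys. To our knowledge, no earlier theorem gives continuous symmetry breaking in the ground state throughout an open set of short-range Hamiltonians. We prove one here.

***Formalism.***— A *move* $\alpha$ consists of a connected set $F_\alpha\subset\Lambda$, a root $x_\alpha\in F_\alpha$, an integer flow $j_\alpha$ on the bonds of $F_\alpha$, and a real function $v_\alpha$ of the charges in $F_\alpha$ with $|v_\alpha(n)|\le w_\alpha(1+|n_{x_\alpha}|)$. It acts by $V_\alpha|n\rangle=v_\alpha(n)|n+\partial j_\alpha\rangle$, where $\partial j$ is the net inflow. We say that $V=\sum_\alpha(V_\alpha+V_\alpha^\dagger)$ has *strength* $\epsilon$ if

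$$\sum_{\alpha:\,F_\alpha\ni x}\epsilon^{-|F_\alpha|}\,e^{|j_\alpha|_1}\,w_\alpha\le1\qquad\text{for all }x.\tag{2}$$

Thus $V$ conserves charge and is real in the charge basis, which expresses time-reversal symmetry. Nothing is assumed about signs or lattice symmetries.

**Theorem 1.** *Let $d\ge2$ and $\zeta>0$. For every sufficiently large $g$ there is $\epsilon>0$ such that the following holds for all $L\ge2$ and all $V$ of strength $\epsilon$. Every ground state of $H=H_0+V$ satisfies*

$$\langle\cos(\theta_x-\theta_y)\rangle\ge1-\zeta\qquad\text{for all }x,y\in\Lambda.\tag{3}$$

*So does every ground state of $H$ within a sector of total charge $N$, for $|N|\le L^d$. If $d\ge3$, so does the Gibbs state of such a sector, at every inverse temperature $\beta\ge1$.*

We outline the proof here and give it in full in the Supplementary Material. The first step (Appendix C) writes the partition function as an integral over real conserved space-time currents,

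$$Z\propto\int dJ\;e^{-|J|^2/2}\sum_SK(S)(J).\tag{4}$$

Here $S$ runs over sets of space-time points, which we call defects. The weights $K(S)$ contain the vortices, the anharmonicity and $V$. Time reversal makes them real. They have both signs and are unbounded, but they are small in $L^4$.

The second step (Appendix B) removes the defects. We replace the weight of an isolated defect by its conditional expectation, given the current outside a large cube. Each annulus that we integrate out improves its integrability (Appendix A):

$$\|\mathbb E[K\mid\text{outside}]\|_{(1+c)p}\le\|K\|_p .\tag{5}$$

After enough annuli, the weight is uniformly small off a negligible set. The small part is smooth, and can be absorbed into the exponent of (4) without spoiling convexity. The remainder and the pairs of nearby defects form a new gas, whose size is $\delta^{3/2}$ if the old one had size $\delta$. Iterating gives $Z\propto\int e^{-\Phi}$ up to a negligible error, with $\Phi$ real and uniformly convex. The sign problem has disappeared, and (3) follows by shifting $J$ by a flow of finite energy from $x$ to $y$ (Appendix D).

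Several ingredients are borrowed. The current representation is the duality used in [8]. Regrouping polymers scale by scale follows [14], and gaining convexity by integrating out some of the fields appears in [15]; see also [16]. For Gaussians, (5) follows from Nelson's theorem [17]. Our proof of it adapts the transport argument of Ascolani, Lavenant and Zanella [18]. What is new is the use of (5) to drive the iteration. It replaces the usual large-field regulators, and no coupling constant has to be tuned.

***Applications.***— Theorem 1 covers random potentials, frustrating further-neighbor hopping, and ring exchange of either sign. It also applies to finite spins. Consider the easy-plane magnet of integer spin $S$,

$$H_S=-\frac{g}{S(S+1)}\sum_{\langle xy\rangle}(S^1_xS^1_y+S^2_xS^2_y)+\frac1{2g}\sum_x(S_x^3)^2 .\tag{6}$$

**Corollary 2.** *Let $d\ge2$, let $g$ be large, and let $S\ge S_0(g)$. For every $q$ there is $\epsilon'>0$ with the following property. Let $W=\sum_FW_F$, summed over connected sets with $|F|\le q$. Suppose each $W_F$ is supported on $F$, is real symmetric in the $S^3$ basis, commutes with $\sum_xS^3_x$, and has $\|W_F\|\le\epsilon'$. Then, for all $L\ge2$, every ground state of $H_S+W$ obeys $L^{-2d}\sum_{x,y}\langle S_x^+S_y^-\rangle\ge S^2/2$.*

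The whole phase is gapless. Let $E_N$ be the lowest energy at charge $N$.

**Corollary 3.** *In Theorem 1 with $\zeta\le\frac12$, we have $E_{N+1}+E_{N-1}-2E_N\le C_gL^{-d}$ for $|N|\le L^d$, with $C_g$ independent of $L$ and $V$.*

Time reversal cannot be dropped from Theorem 1. The substitution $\theta_x\to\theta_x+\vartheta x_1$ changes $H_0$ by charge-conserving bond terms of size $g\vartheta$. It turns the order into a spiral, which violates (3) for every small $\vartheta\neq0$ once $L$ is large.

***Outlook.***— We have shown that U(1) symmetry breaking withstands all weak local perturbations that respect charge conservation and time reversal. Our thresholds are not quantitative, and $\epsilon$ depends on $g$. The starting point must be semiclassical, so the spin-½ XY model is not covered. We do not derive the Goldstone dispersion. Non-Abelian symmetries, which have no linear current representation, remain open.

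---

# Supplementary material

## Appendix A: Conserved currents and convex actions

Throughout, $D=d+1$ and $\beta\ge1$. If $d=2$ we also assume $\beta\ge L$. Fix an odd integer $m\ge3$ and put $\tau=\beta/(m\lceil\beta\rceil)$, so that $\frac12\le m\tau\le1$. Constants $C,c>0$ depend only on $d$ unless stated otherwise. In particular they do not depend on $m,g,L,\beta$.

### A.1. Space-time geometry

**Definition A.1** (Currents). Regard $\Lambda\times(\tau\mathbb Z/\beta\mathbb Z)$ as a cubical complex with boundary operator $\partial$. A *current* is a real 1-chain. We declare distinct cells orthogonal. A cell has squared norm $\tau/g$ if it extends in time, and $1/(g\tau)$ otherwise. Thus
$$|J|^2=\sum_e\hat J_e^2,\qquad\hat J_e=J_e/\sigma_e,$$
where $\sigma_e^2=g\tau$ on spatial edges and $\sigma_e^2=g/\tau$ on temporal edges. We write $|J|_U$ for the norm of the restriction to $U$.

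For a set $U$ of cells, $\mathcal W(U)$ is the span of the boundaries of the plaquettes in $U$. Let $\mathcal W$ be the span of all plaquette boundaries, and $P$ the orthogonal projection onto $\mathcal W$. The letter $\mathcal J$ denotes a coset of $\mathcal W$.

In an orthonormal basis, $\partial$ is a difference operator with mesh $1$ in space and mesh $\tau$ in time.

**Definition A.2** (Points and locality). The set of *points* is $\mathcal Z=\Lambda\times(\frac{m\tau}2\mathbb Z/\beta\mathbb Z)$. Distances are taken in the sup norm on $\Lambda\times\mathbb R/\beta\mathbb Z$. Assign each edge to the point with the same site as its lower endpoint and with the time nearest to its center. There are no ties because $m$ is odd. The edges assigned to $z$ form *block* $z$, and $|J|_z$ is the norm on this block.

For $S\subset\mathcal Z$, let $Q(S,r)$ be the set of cells having a vertex within distance $r$ of $S$. A function on $\mathcal J$ is *$r$-local at $S$* if it is invariant under translation by $\mathcal W(Q(S,r)^c)$.

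Let $G$ be the group generated by time translation by $m\tau$ and by the reflection $t\to-t$. The reflection acts on currents by keeping the sign of temporal components and reversing that of spatial ones. All of the above is $G$-invariant.

**Proposition A.3** (Splitting). *Let $r\ge1$, and let the points of $S$ be at mutual distance at least $20r$. Every $h\in\mathcal W$ can be written as $h_1+h_2$ with*
$$h_1\in\mathcal W(Q(S,5r)),\qquad h_2\in\mathcal W(Q(S,r)^c),\qquad|h_1|\le C|h|_{Q(S,5r)}.$$

*Proof.* The construction is local, so it suffices to treat $S=\{z\}$. Let $Q=Q(z,5r)$. Every cell containing a cell of $Q$ lies in $Q$. Hence restriction to $Q$ is a chain map onto a complex $(Q,\partial_Q)$, which is a tensor product of one-dimensional complexes. Each factor is one of the following:

- an interval with both end vertices removed, with homology in degree 1;
- an interval with one end vertex removed, with no homology;
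- the whole spatial interval, with homology in degree 0;
- the whole time circle, with homology in degrees 0 and 1.

A spatial factor of the first type requires $10r<L-1$, and one of the third type requires $10r\ge L-1$. When $d=2$, the fourth type requires $10r\ge\beta-\tau\ge L-1$. By the Künneth formula, any homology therefore lies in degrees $\le1$ or in degrees $\ge3$. So $H_2(Q)=0$.

The Hodge Laplacian of $Q$ is the sum of those of the factors, and each factor has length at most $Cr$. Its nonzero eigenvalues are therefore at least $c/r^2$, uniformly in $\tau$.

Write $h=\partial A$. Since $h|_Q=\partial_Q(A|_Q)$, there is a 2-chain $A'$ on $Q$ with $\partial_QA'=h|_Q$ and $|A'|\le Cr|h|_Q$. Since $H_2(Q)=0$, we have $A|_Q-A'=\partial_QB$ for a 3-chain $B$ on $Q$. Replacing $A$ by $A-\partial B$, we may assume $A=A'$ on $Q$.

Let $\chi$ be a $1/r$-Lipschitz function of the center of a cell, equal to $1$ within $2r$ of $z$ and to $0$ beyond $3r$. Set $h_1=\partial(\chi A)$ and $h_2=\partial((1-\chi)A)$. Then $|h_1|\le|h|_Q+Cr^{-1}|A'|$. ∎

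### A.2. Hypercontractivity

**Definition A.4** (Action). An *action* is a $C^2$ function $\Phi$ on $\mathcal J$ with $\frac12|h|^2\le\partial_h^2\Phi\le\frac32|h|^2$ for all $h\in\mathcal W$. Its probability measure is $\nu\propto e^{-\Phi}dJ$. We write
$$\mathbb E_\Phi^UF(J)=\frac{\int_{\mathcal W(U)}F(J+h)\,e^{-\Phi(J+h)}\,dh}{\int_{\mathcal W(U)}e^{-\Phi(J+h)}\,dh}$$
for the conditional expectation, and set it to zero on the null set where it diverges.

We use the standard consequences of uniform convexity [19]. If $X$ is $\ell$-Lipschitz, then
$$\operatorname{Var}_\nu X\le2\ell^2,\qquad\nu\big(e^{X-\nu(X)}\big)\le e^{\ell^2}.\tag{A1}$$
The same holds for the conditional measures.

**Proposition A.5** (Hypercontractivity). *Let $S$ and $r$ be as in Proposition A.3, let $\Phi$ be an action, and let $F$ be $r$-local at $S$. For all $p\ge2$,*
$$\big\|\mathbb E_\Phi^{Q(S,5r)}F\big\|_{L^{(1+c)p}(\nu)}\le\|F\|_{L^p(\nu)} .$$

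*Proof.* We adapt the argument of [18]. Let $\mathcal W_1=\mathcal W(Q(S,5r))$. Let $\mathcal W_2$ be the part of $\mathcal W(Q(S,r)^c)$ orthogonal to its intersection with $\mathcal W_1$. By Proposition A.3, $\mathcal W=\mathcal W_1\oplus\mathcal W_2$, and the components of $h$ obey $|h_1|^2+|h_2|^2\le C_1|h|^2$ for a constant $C_1\ge1$. Put $t=1/(3C_1)$ and $s=2-t$.

We claim that if $f_i\ge0$ is $\mathcal W_i$-invariant, then
$$\nu(f_1f_2)\le\|f_1\|_s\|f_2\|_s .\tag{A2}$$
By approximation, we may assume that each $\log f_i$ is bounded and smooth. Let $\mu\propto f_1f_2\,\nu$. Choose linear coordinates adapted to $\mathcal W_1\oplus\mathcal W_2$, and let $T$ be the triangular (Knothe–Rosenblatt) map carrying $\mu$ to $\nu$.

Write $T(J)-J=h=h_1+h_2$ and define $T_i(J)=J+th_i$. These maps are also triangular with positive diagonal. Concavity of the logarithm on each diagonal entry gives
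$$\log\det\nabla T_1+\log\det\nabla T_2\ge t\log\det\nabla T .$$
The bounds on the Hessian give
$$\sum_i[\Phi(T_iJ)-\Phi(J)]\le t\,\partial_h\Phi+\tfrac34t^2C_1|h|^2\le t\,[\Phi(TJ)-\Phi(J)] .$$

Let $\mathrm{Ent}$ denote relative entropy with respect to $\nu$. By a change of variables, $\mathrm{Ent}(T_{i\#}\mu)-\mathrm{Ent}(\mu)=\mu(\Phi\circ T_i-\Phi-\log\det\nabla T_i)$. The same formula holds for $T$, and $\mathrm{Ent}(T_\#\mu)=0$. Hence
$$\mathrm{Ent}(T_{1\#}\mu)+\mathrm{Ent}(T_{2\#}\mu)\le s\,\mathrm{Ent}(\mu).$$
Since $f_i\circ T_i=f_i$, the Gibbs variational principle gives $\log\nu(f_i^s)\ge s\,\mu(\log f_i)-\mathrm{Ent}(T_{i\#}\mu)$. Summing over $i$ proves (A2), because $\mu(\log f_1f_2)-\mathrm{Ent}(\mu)=\log\nu(f_1f_2)$.

By duality, (A2) says that the conditional expectation is a contraction from $\mathcal W_2$-invariant functions in $L^s$ to $L^{s/(s-1)}$. Apply this to $|F|^{p/s}$ and use Jensen's inequality. This proves the proposition with $1+c=1/(s-1)$. ∎

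**Proposition A.6** (Smoothing). *Let $F$ be $r$-local at $z$ with $|F|\le t$, and let $a=\mathbb E_\Phi^{Q(z,5r)}F$. Then $a$ is $C^2$, and $|\partial_h^ia|\le Ct|h|^i$ for $i=1,2$. If $a$ is $R$-local at $z$, then $|h|$ can be replaced by $|h|_{Q(z,5R)}$.*

*Proof.* Split $h=h_1+h_2$ by Proposition A.3. The function $a$ is invariant under $h_1$, and $F$ is invariant under $h_2$. So derivatives along $h$ fall only on the density. With $X=\partial_{h_2}\Phi$, and with expectations taken in the conditional measure,
$$\partial_ha=-\operatorname{Cov}(F,X),\qquad\partial_h^2a=-\operatorname{Cov}(F,\partial^2_{h_2}\Phi)+\mathbb E\big[(F-\mathbb EF)(X-\mathbb EX)^2\big].$$
Now $|h_2|\le C|h|$, and $X$ is $\frac32|h_2|$-Lipschitz, so (A1) gives the bounds. For the last claim, split $h$ at radius $R$ and discard $h_2$. ∎

## Appendix B: Absorbing a signed defect gas

**Definition B.1** (Defect gas). A *defect gas of range $r$* is a family of real functions $K(S)$ on $\mathcal J$, indexed by $S\subset\mathcal Z$, with $K(\emptyset)=1$. Each $K(S)$ is $r$-local at $S$ and integrable against $e^{-|J|^2/2}$. Moreover $K(S\cup S')=K(S)K(S')$ whenever $\operatorname{dist}(S,S')>r$.

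**Theorem B.2.** *For every small $\eta>0$ there are $\delta>0$, radii $5=r_0<r_1<\cdots$ and numbers $t_k>0$ with $\sum_kt_kr_{k+1}^D\le\eta$, all depending only on $d$ and $\eta$, with the following properties. To each defect gas $K_0$ of range $5$ one can associate defect gases $K_k$ of range $r_k$, and functions $\varphi_{k,z}$ that are $r_{k+1}$-local at $z$, such that:*

1. *For $i=0,1,2$,*
$$|\partial_h^i\varphi_{k,z}|\le Ct_k\,|h|^i_{Q(z,r_{k+1})}.\tag{B1}$$
*Hence each $\Phi_k=\frac12|J|^2-\sum_{l<k}\sum_z\varphi_{l,z}$ is an action.*
2. *The integral $\int e^{-\Phi_k}\sum_SK_k(S)\,dJ$ does not depend on $k$.*
3. *The construction commutes with $G$. It is also local, in the following sense. Let $I_*$ be a current vanishing on $Q(z,2r_{k+1})$. Let $K_0'$ be a gas on $\mathcal J+I_*$ with $K_0'(S)(J+I_*)=K_0(S)(J)$ for all $S$ within $r_{k+1}$ of $z$. Then $\varphi'_{k,z}(J+I_*)=\varphi_{k,z}(J)$.*
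4. *Fix $k_*$, and let $\nu\propto e^{-\Phi_{k_*}}$. If $\|K_0(S)\|_{L^4(\nu)}\le\delta^{|S|}$ for all $S$, then $\|K_{k_*}(S)\|_{L^2(\nu)}\le\delta_{k_*}^{|S|}$ for all $S$, where $\delta_k=\delta^{(3/2)^k}$.*

Parts 1–3 need no smallness assumption. We may therefore carry out the whole construction first, and then estimate every scale in the final measure $\nu$.

*Proof.* **Parameters.** Put $t_k=\delta_k^{9/10}$ and $q_k=2^{k+3}$. Let $p_0=4$ and $1/p_{k+1}=1/p_k+1/q_k$, so that $p_k\ge2$. With $c$ from Proposition A.5, let $n_k$ be the least integer with $(1+c)^{n_k}\ge10q_k$. Set
$$R_k=20^{n_k+1}r_k,\qquad r_{k+1}=30R_k .$$
Then $\log r_k\le C(k+1)^2$, while $\delta_k$ decays doubly exponentially. So for small $\delta$ we have $\sum_kt_kr_{k+1}^D\le\eta$, and any fixed power of $2^{n_k}r_{k+1}$ is at most $\delta_k^{-1/100}$ for all $k$.

We now describe step $k$, dropping the index $k$ from $K,\delta,t,n,R,p,q$.

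**Smoothing.** Let $\rho_i=20^ir_k$ and $\mathbb E_i=\mathbb E_{\Phi_k}^{Q(z,\rho_i)}$. The non-Gaussian terms of $\Phi_k$ are $r_k$-local. Hence $\mathbb E_i$ maps $\rho_i$-local functions at $z$ to $4\rho_i$-local ones. Define $F_z=\mathbb E_nK(\{z\})$ and
$$a_z=\mathbb E_{n+1}\big[F_z\mathbf 1_{|F_z|\le t}\big],\qquad b_z=\mathbb E_{n+1}\big[F_z\mathbf 1_{|F_z|>t}\big].$$
Both are $4R$-local. Set $\varphi_{k,z}=\log(1+a_z)$. Proposition A.6 gives (B1). Since $\sum_z|h|^2_{Q(z,r)}\le Cr^D|h|^2$, the function $\Phi_{k+1}$ is an action when $\eta$ is small.

Let $I(S)$ be the set of points of $S$ at distance more than $10R$ from the rest of $S$. No term of $\Phi_k$ couples the cubes $Q(z,R)$ around two such points. Therefore
$$\widetilde K(S):=\mathbb E_{\Phi_k}^{Q(I(S),R)}K(S)=K(S\setminus I(S))\prod_{z\in I(S)}(a_z+b_z).$$
This is a defect gas of range $10R$, and each term has the same integral against $e^{-\Phi_k}$ as before.

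**Absorbing.** Let $c_z=(1+a_z)^{-1}-1$ and
$$\widehat K(S)=\sum_{S_1\cup S_2=S}\widetilde K(S_1)\prod_{z\in S_2}c_z,$$
where $S_1$ and $S_2$ may overlap. Then $\widehat K$ has range $10R$, and
$$\sum_S\widetilde K(S)=\prod_z(1+a_z)\sum_S\widehat K(S),\qquad\widehat K(\{z\})=\frac{b_z}{1+a_z}.$$

**Relabeling.** Join two points of $S$ if their distance is at most $10R$. In each connected component, choose uniformly at random a smallest subset that contains or neighbors every point. Let $\mathsf D(S)$ be the union of these subsets. A component with at least two points contributes at most half of its points, because either color class of a spanning tree would do. Define
$$K_{k+1}(S')=\sum_S\operatorname{Prob}[\mathsf D(S)=S']\,\widehat K(S).$$
Each contributing $S$ lies within $10R$ of $S'$. So $K_{k+1}$ is a defect gas of range $30R$, and part 2 holds.

Every operation above commutes with $G$. It uses only data from the previous step within distance $12R$. Part 3 follows by induction, since $12R+r_k\le r_{k+1}$.

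**Estimates.** All norms now refer to $\nu$. We show by induction that $\|K_k(S)\|_{p_k}\le\delta_k^{|S|}$ for $k\le k_*$.

Let $U\subset Q(I,R)$. The terms of $\Phi_{k_*}-\Phi_k$ that vary along $\mathcal W(U)$ have total sup norm at most $C\eta|I|$. Hence
$$|\mathbb E^U_{\Phi_k}F|\le2^{|I|}\,\mathbb E^U_{\Phi_{k_*}}|F| .\tag{B2}$$
In particular, $\|\widetilde K(S)\|_p\le(2\delta)^{|S|}$. Since $|c_z|\le2t$, it follows that
$$\|\widehat K(S)\|_p\le(6t)^{|S|}.\tag{B3}$$

Isolated points do better. Let the points of $I$ be at mutual distance more than $10R$. Put $G_0=K(I)$ and $G_i=\prod_{z\in I}\mathbb E_iK(\{z\})$. Then $G_i$ is $4\rho_i$-local at $I$, and $G_{i+1}$ is its conditional expectation over $Q(I,20\rho_i)$. Applying (B2) and Proposition A.5 a total of $n$ times gives
$$\Big\|\prod_{z\in I}F_z\Big\|_{10q}\le(2^n\delta)^{|I|}.$$
Now use $|F_z|\mathbf 1_{|F_z|>t}\le t^{-9}|F_z|^{10}$, and (B2) once more:
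$$\Big\|\prod_{z\in I}\widehat K(\{z\})\Big\|_q\le\big(2^{10n+2}\delta^{10}t^{-9}\big)^{|I|}=\big(2^{10n+2}\delta^{19/10}\big)^{|I|}.\tag{B4}$$

Consider a set $S$ contributing to $K_{k+1}(S')$. It is the disjoint union of $I=I(S)\subset S'$ and a set $S^\circ$. Let $l=|S'\setminus I|$. Then $|S^\circ|\ge2l$, and $S^\circ$ lies within $10R$ of $S'\setminus I$. It is thus a subset of a fixed set of at most $lv$ points, where $v=CR^D$. Since $6tv\le1$,
$$\sum_{S^\circ}(6t)^{|S^\circ|}\le(6tv)^{2l}\sum_{S^\circ}v^{-|S^\circ|}\le(36e\,v^2t^2)^l .$$
Apply Hölder's inequality to $\widehat K(S)=\widehat K(S^\circ)\prod_{z\in I}\widehat K(\{z\})$, using (B3) and (B4). Summing over $I\subset S'$ gives
$$\|K_{k+1}(S')\|_{p_{k+1}}\le\big(2^{10n+2}\delta^{19/10}+36e\,v^2\delta^{18/10}\big)^{|S'|}\le\delta^{3|S'|/2}.$$
This completes the induction. ∎

## Appendix C: The quantum model as a defect gas

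### C.1. Statement

Fix sites $x_+\ne x_-$ and a charge $|N|\le L^d$. For $s=0,\pm1$, let
$$Z_s=\operatorname{Tr}_N\big[e^{is(\theta_{x_+}-\theta_{x_-})}e^{-\beta H}\big].$$
Let $\mathcal J_s$ be the set of currents with total flux $N$ between consecutive time slices and with $\partial J=s(\delta_{(x_-,0)}-\delta_{(x_+,0)})$. It is a coset of $\mathcal W$. Its integer points form a coset of the lattice of integer boundaries.

There is a current $f$ with
$$\mathcal J_s=\mathcal J_0+sf,\qquad|f|^2\le C/g .\tag{C1}$$
To construct it, group the vertices above each site into runs of $m$, and spread each source evenly over its run. This costs $C/g$. A flow on the coarse lattice of runs lifts to a current of at most $C/g$ times its energy. Finally, the effective resistance between two points of a cube of dimension at least three is bounded. We use the cube $\Lambda$ if $d\ge3$, and $L$ layers of runs if $d=2$.

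Let $J^\perp=(1-P)J$, which is constant on $\mathcal J_s$. For $s=0$ it is the uniform temporal current of density $N/L^d$. With (C1), this gives $|J^\perp|_z\le C$ in all three sectors.

**Theorem C.1.** *Given $\delta,C_0>0$, one can choose $m$ such that for every large $g$ there is $\epsilon>0$ with the following property. If $V$ has strength $\epsilon$, there are defect gases $K^s$ of range $5$ on $\mathcal J_s$ with*
$$Z_s=\mathcal N\int_{\mathcal J_s}e^{-|J|^2/2}\sum_SK^s(S)\,dJ,\tag{C2}$$
*where $\mathcal N>0$ does not depend on $s$. Moreover:*

1. *$\|K^s(S)\|_{L^4(\nu)}\le\delta^{|S|}$ for every action whose mean current obeys $\sup_z|\nu(J)|_z\le C_0$.*
2. *$K^0$ is $G$-covariant. If $I_*$ is an integer current with $\mathcal J_0+I_*=\mathcal J_1$ that vanishes on $Q(S,5)$, then $K^s(S)(J+sI_*)=K^0(S)(J)$.*

The rest of this appendix proves the theorem. Constants may now depend on $C_0$, and $C_m$ may also depend on $m$. The symbol $o(1)$ refers to $g\to\infty$ at fixed $m$.

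### C.2. Histories

Expand $e^{-\beta H}$ in the hopping terms and in $V$. In finite volume $V$ is bounded relative to $(1+\sum_xn_x^2)^{1/2}$, so the series converges. The absolute convergence needed for the rearrangements below follows from the bounds of Section C.5, applied with the Gaussian action.

A *history* consists of three kinds of data:

- On each temporal edge $e$, the charge $n_e$ at the center of $e$.
- On each spatial edge at time $k\tau$, the path of hops across that bond during $[(k-\frac12)\tau,(k+\frac12)\tau]$. Its law $\mathbf P$ is that of a symmetric $\pm1$ walk with jump rate $g$.
- A finite set of *events*. Each is an operator $V_\alpha$ or $V_\alpha^\dagger$ together with a time, integrated with Lebesgue measure. We place each event on the nearest time slice.

These data determine the charge $n_x(t)$ along every temporal edge. Up to a constant factor, the weight of a history is
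$$\prod_{e\text{ temporal}}\exp\Big(-\frac1{2g}\int_en_x(t)^2dt\Big)\prod_{\rm events}(-v_\alpha).$$
The charges, the net hops and the flows $\pm j_\alpha$ add up to an integer current $I$. Then $Z_s$ is the total weight of the histories with $I\in\mathcal J_s$. The insertion at time $0$ lies between temporal edges, so it enters only through this constraint.

For a spatial edge, let $Y_e$ be the range (maximum minus minimum) of its path, divided by $\sigma_e$. Put $Y_*=g^{1/10}$, and call $e$ *bad* if $Y_e>Y_*$. *Mark* the endpoints of bad edges. For each event, also mark the copy of $F_\alpha$ in its time slice. An edge is *hidden* if it is bad, or if it is temporal and has a marked endpoint.

The *hidden data* $\Omega$ are the events, the bad edges with their paths, and the charges on hidden temporal edges. Let $j$ be their contribution to $I$, and put $I'=I-j$. Define
$$\|\Omega\|=\sum_e|\hat\jmath_e|+\#\{\text{marked vertices}\}.$$

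Given $\Omega$ and $I'$, we sample the paths on the other spatial edges as independent bridges with endpoints $I'_e$. Let $\gamma_e(k)=e^{-k^2/2\sigma_e^2}$, multiplied by $(2\pi\sigma_e^2)^{-1/2}$ if $e$ is spatial. The weight becomes
$$\prod_e\gamma_e(I'_e)\;\cdot\;W\;\cdot\prod_{e\text{ not hidden}}\psi_e .\tag{C3}$$
Here $W$ is the product of the event factors, the charging weights of the hidden temporal edges, and $\mathbf 1_{I'_e=0}/\gamma_e(0)$ for each hidden edge. The remaining factors are
$$\psi_e=\mathbf 1_{Y_e\le Y_*}\frac{\mathbf P(I'_e)}{\gamma_e(I'_e)}\quad\text{(spatial)},\qquad\psi_e=\exp\Big(-\frac1{2g}\int_e\big(n_x(t)^2-n_e^2\big)dt\Big)\quad\text{(temporal)},$$
where $\mathbf P(k)$ is the probability of $k$ net hops. We reset a temporal $\psi_e$ to $1$ if an adjacent bridge has $Y>Y_*$. This does not change the product.

Since $Y_*=o(\sigma_e^{1/3})$, the local limit theorem in the Cramér range [20] gives $\mathbf P(k)/\gamma_e(k)=1+o(1)$ uniformly for $|k|\le2Y_*\sigma_e$. Put $y_e=\min(Y_e,Y_*)$. By the reflection principle, a bridge has $y_e\ge u$ with probability at most $3\exp(\hat I_e'^{\,2}-u^2/4)$; this is trivial unless $2|\hat I'_e|<u\le Y_*$. Hence
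$$\mathbb E\,e^{y_e^2/8}\le Ce^{\hat I_e'^{\,2}}.\tag{C4}$$

### C.3. Spreading the hidden current

The hidden current has tails heavier than Gaussian. To measure its effect against a convex action, we first spread it out by adding a boundary.

**Proposition C.2.** *To each $\Omega$ one can assign currents $\tilde\jmath,w$, a 2-chain $A'$ and a set $X\subset\mathcal Z$ such that*
$$j-\tilde\jmath=\partial A',\qquad P\tilde\jmath=Pw,\qquad|X|+|w|^2+\sum_e|\hat w_e|\le C_m\|\Omega\|.$$
*The blocks of $X$ contain the supports of $\tilde\jmath$ and $w$, the edges of the plaquettes of $A'$, and all edges within two lattice steps of a marked vertex. The assignment is $G$-covariant, and additive over hidden data whose sets $X$ are more than $5$ apart.*

*Proof.* In this proof, distances are sup distances counted in lattice steps. Let $\Delta$ be the Hodge Laplacian on currents, and let $\Delta'=\partial\partial^*$ be its plaquette part. Both spectra lie in $[0,\lambda_*]$, where $\lambda_*=4d+4\tau^{-2}$.

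We use polynomial filters in the spirit of [21]. Define
$$p_\ell(\lambda_*\sin^2\vartheta)=\Big(\frac{\sin\ell\vartheta}{\ell\sin\vartheta}\Big)^{2D},\qquad p_\infty=\mathbf 1_{\{0\}} .$$
For finite $\ell$ this is a polynomial of degree less than $D\ell$. It satisfies $p_\ell(0)=1$ and $0\le p_\ell(\lambda)\le\min\{1,(\lambda_*/\ell^2\lambda)^D\}$.

The eigenvectors of $\Delta$ are products of trigonometric functions. Summing over them shows that, in the orthonormal basis of edges, every entry of $p_\ell(\Delta)p_{\ell'}(\Delta)$ is at most $C_m/v(\ell)$ in modulus. Here $v(\ell)=\min(\ell,L)^d\min(\ell,\beta/\tau)$.

The *mass* of a set of edges is the sum of $|\hat\jmath_e|$ over it. For $e$ in the support of $j$, let $\ell_e$ be the least $\ell\ge1$ such that the ball of radius $2D\ell$ around $e$ has mass at most $v(\ell)$. If there is no such $\ell$, put $\ell_e=\infty$. Call this ball $B_e$, and set
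$$\tilde\jmath=\sum_ej_e\,p_{\ell_e}(\Delta')e,\qquad w=\sum_{e:\,\ell_e<\infty}j_e\,p_{\ell_e}(\Delta)e .$$
Let $X$ consist of the blocks that meet some $B_e$ or come within two steps of a marked vertex.

Since $p_\ell(0)=1$, the current $e-p_{\ell_e}(\Delta')e$ is the boundary of a canonical 2-chain in $B_e$. These chains define $A'$. Since $\Delta=\Delta'$ on $\mathcal W$, we have $P\tilde\jmath=Pw$.

Two terms of $w$ with $\ell_{e'}\le\ell_e$ overlap only if $e'\in B_e$. Therefore
$$|w|^2\le2\sum_e|\hat\jmath_e|\,\frac{C_m}{v(\ell_e)}\sum_{e'\in B_e}|\hat\jmath_{e'}|\le C_m\|\Omega\| .$$
If $\ell_e>1$, minimality shows that the mass of $B_e$ is at least $c$ times its number of edges. By the Vitali covering lemma, such balls cover at most $C\|\Omega\|$ edges. A ball with $\ell_e=1$ has bounded size and touches a marked vertex. This bounds $|X|$. The bound on $\sum|\hat w_e|$ then follows from the Cauchy–Schwarz inequality. Additivity holds because $\ell_e$ is determined by $j$ inside $B_e$. ∎

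### C.4. From integer to real currents

Choose an integer current $J_*\in\mathcal J_s$, and write $J=J_*+\partial A$. Let $\xi$ be a 3-chain with independent entries, uniform in $[0,1)$. Define
$$\operatorname{Rd}(J)=J_*+\partial\lfloor A+\partial\xi\rceil,$$
where $\lfloor\cdot\rceil$ rounds each entry to the nearest integer. Every 2-cycle of our complex is a boundary, so the law of $\operatorname{Rd}(J)$ does not depend on the choice of $A$. This law is covariant under adding integer boundaries to $J$, and it does not depend on $J_*$. It follows that
$$\sum_{I\in\mathcal J_s\text{ integer}}F(I)=\mathcal N'\int_{\mathcal J_s}\mathbb E_\xi F(\operatorname{Rd}(J))\,dJ,$$
with $\mathcal N'$ independent of $s$.

Apply this to (C3) at fixed $\Omega$, and translate $J$ by $j-\tilde\jmath=\partial A'$. Then
$$I'=J-\tilde\jmath+\partial\varrho,$$
where the 2-chain $\varrho$ is the rounding error of $A+A'+\partial\xi$. Its entries are at most $\frac12$ in modulus. For each block define
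$$1+f_z=\prod_{e\in z}\exp\Big(\frac{(J-\tilde\jmath)_e^2-I_e'^2}{2\sigma_e^2}\Big)\prod_{e\in z,\ e\text{ not hidden}}\psi_e .$$
Expanding $\prod_{z\notin X}(1+f_z)$ gives (C2), with
$$K^s(S)=\int_{X(\Omega)\subset S}d\Omega\;e^{\langle J,\tilde\jmath\rangle-|\tilde\jmath|^2/2}\;\mathbb E\Big[W\prod_{z\in X}(1+f_z)\prod_{z\in S\setminus X}f_z\Big].\tag{C5}$$
The expectation is over $\xi$ and the bridges.

Formula (C5) is real. It involves $J_*$, $A$, $\xi$ and the bridges only on $Q(S,2)$. The measure $d\Omega$ is a product measure, and the entries of $\xi$ and the bridges are independent. So $K^s$ is a defect gas of range $5$.

Taking $J_*+sI_*$ as the reference current in sector $s$ gives the identity in part 2. For $G$-covariance, take $J_*$ to be temporal and independent of time. Reversing time exchanges $V_\alpha$ with $V_\alpha^\dagger$ and preserves all weights, since $v_\alpha$ is real.

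### C.5. Bounds

We first sum over the hidden data. Let $\overline W(\Omega)$ be the supremum of $|W|$ over all $I'$, and over all bridges with $Y_e\le Y_*$ in the blocks of $X$. For other bridges, the integrand of (C5) vanishes.

**Proposition C.3.** *Fix $m$ and $\kappa>0$. If $g$ is large, and $\epsilon$ is small depending on $g$, then*
$$\int_{X(\Omega)\subset S}\overline W(\Omega)\,e^{\kappa\|\Omega\|}\,d\Omega\le2^{|S|}.$$

*Proof.* On a hidden temporal edge, $|n_x(t)-n_e|/\sigma_e\le\Upsilon_e$, where $\Upsilon_e$ counts the adjacent paths and events. Both $\sum_e\Upsilon_e$ and $\|\Omega\|-\sum_{e}|\hat n_e|$, with the sums taken over hidden temporal edges, are at most
$$C\Big(Y_*\,\#\{\text{marked vertices}\}+\sum_{e\text{ bad}}Y_e+\sum_{\rm events}\frac{|j_\alpha|_1}{\sqrt{g\tau}}\Big).$$
The charging weight of such an edge is at most
$$e^{-(|\hat n_e|-\Upsilon_e)_+^2/2}\le C_\kappa e^{-(\kappa+2)(|\hat n_e|-\Upsilon_e)} .$$
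Suppose $k_e$ events have their root and their time on $e$. Their factors $v_\alpha$ contribute at most
$$\Big(\prod w_\alpha\Big)\,\sigma_e^{k_e}\,k_e!\;e^{1+|\hat n_e|+\Upsilon_e}.$$
After including $e^{\kappa|\hat n_e|}$, a factor $e^{-|\hat n_e|}$ remains. Its sum over $n_e$ is at most $C\sigma_e$.

For large $g$, the total cost is therefore at most $e^{C_\kappa Y_*}$ per marked vertex, $e^{C_\kappa Y_e}$ per bad edge, and $\sigma_ew_\alpha e^{|j_\alpha|_1}$ per event, times $\prod_ek_e!$. Powers of $g$ have been absorbed into $e^{C_\kappa Y_*}$.

Doob's inequality gives $\mathbf P(Y_e>u)\le2e^{-Y_*u/8+Y_*^2/16}$. So the bad paths on one edge, together with their two marked vertices, contribute at most $e^{-cY_*^2}=o(1)$.

For events, $k_e!$ cancels the factorial from integrating over unordered times. By (2), the events rooted on one temporal edge then contribute at most $\sum_{k\ge0}(C\sigma_e\epsilon\,e^{C_\kappa Y_*})^k$. This tends to $1$ as $\epsilon\to0$. Each block contains at most $Cm$ edges, and the claim follows. ∎

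*Proof of Theorem C.1, part 1.* Define
$$q_z(J)=1+\sum_{e\text{ temporal}}\hat J_e^2+\tau\sum_{e\text{ spatial}}\hat J_e^2,\qquad q_z^+=q_z(I')+\tau\sum_{e\text{ spatial, not hidden}}y_e^2 .$$
The sums run over the edges that lie in block $z$ or share a vertex with it.

Consider a temporal edge that is not hidden. Unless $\psi_e$ was reset to $1$, we have $|n_x(t)-n_e|/\sigma_e\le\tau\sum y_{e'}$, summed over the adjacent spatial edges. In either case,
$$|\log\psi_e|\le\tau^{1/2}\hat I_e'^{\,2}+C\tau^{3/2}\sum y_{e'}^2 .$$
A nonzero spatial $\psi_e$ equals $1+o(1)$. The rounding factor of an edge has logarithm at most $o(1)(1+\hat I_e'^{\,2})$ in modulus. If some $\psi_e$ in block $z$ vanishes, then $f_z=-1$ and $q_z^+\ge\tau Y_*^2\ge1/\tau$. So for large $g$, in every case,
$$|f_z|\le C\tau^{1/4}e^{C\tau^{1/4}q_z^+},\qquad|1+f_z|\le e^{C\tau^{1/4}q_z^+}.$$

By (C4) and Jensen's inequality, averaging over the bridges replaces $\sum_{z\in S}q_z^+$ in the exponent by $C\sum_{z\in S}q_z(I')$. This is at most $C\sum_{z\in S}q_z(J)+C|\tilde\jmath|^2$. For large $m$, the last term is absorbed by the factor $e^{-|\tilde\jmath|^2/2}$ in (C5). Thus
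$$|K^s(S)|\le(C\tau^{1/4})^{|S|}\;e^{C\tau^{1/4}\sum_{z\in S}q_z(J)}\int_{X(\Omega)\subset S}\overline W\,\tau^{-|X|/4}\,e^{\langle J,\tilde\jmath\rangle}\,d\Omega .\tag{C6}$$
We bound the two exponentials in $L^8(\nu)$.

For the second, Proposition C.2 gives $\langle J,\tilde\jmath\rangle=\langle J^\perp,j-w\rangle+\langle J,w\rangle$. The normalized components of $J^\perp$ and of $\nu(J)$ are bounded. So (A1) yields
$$\|e^{\langle J,\tilde\jmath\rangle}\|_8\le e^{C_m\|\Omega\|}.\tag{C7}$$

For the first, we use charge conservation. If $h\in\mathcal W$, the values of $\hat h$ on consecutive temporal edges differ by $\tau$ times a signed sum of at most $2d$ spatial values. Comparing $\hat h_e$ with its average over $m$ consecutive temporal edges gives
$$|\hat h_e|\le\big(m^{-1/2}+\tau\sqrt{2dm}\big)|h|\le C\tau^{1/2}|h| .$$
So the diagonal entries of $P$ on temporal edges are at most $C\tau$. Write $\sum_{z\in S}q_z(J)=|S|+\langle J,BJ\rangle$. Then $0\le B\le C$ and $\operatorname{tr}PBP\le C|S|$. Also $\langle\nu(J),B\,\nu(J)\rangle\le C|S|$.

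For any $0\le B'\le\frac18$, a Hubbard–Stratonovich transformation and (A1) give
$$\nu\big(e^{\langle J-\nu(J),\,B'(J-\nu(J))\rangle}\big)\le e^{4\operatorname{tr}PB'P}.$$
Hence, for large $m$, the first exponential in (C6) has $L^8$ norm at most $C^{|S|}$.

Now apply the inequalities of Minkowski and Hölder to (C6). Use (C7), the bound $|X|\le C_m\|\Omega\|$, and Proposition C.3 with $\kappa$ depending on $m$. The result is $\|K^s(S)\|_4\le(C\tau^{1/4})^{|S|}$, with $C$ independent of $m$. Choose $m$ so that $Cm^{-1/4}\le\delta$, then $g$, then $\epsilon$. ∎

## Appendix D: Spontaneous symmetry breaking

Apply Theorem B.2 to the three gases $K^s$. Choose $k_*$ so large that $(1+\delta_{k_*})^{|\mathcal Z|}\le1+\eta$. Write $\Phi^s$ for the final actions and $\nu^s$ for their measures. To use part 4 of that theorem, we must bound the mean currents. The next two propositions do so using only parts 1 and 3.

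### D.1. The final measures

**Proposition D.1.** $\sup_z|\nu^0(J)|_z\le C$.

*Proof.* Integration by parts gives $\nu^0(\partial_h\Phi^0)=0$ for $h\in\mathcal W$. By (B1), the functional $h\mapsto\nu^0(\partial_h\varphi_{k,z})$ is represented by a current of norm at most $Ct_k$, supported in $Q(z,r_{k+1})$. Summing over $k$ and $z$,
$$\nu^0(J)=J^\perp+Pv,\qquad\sup_z|v|_z\le C\eta .$$
Since $\nu^0$ is $G$-invariant, we may average $v$ over $G$ and assume it is invariant too. Write $v=\bar v+v'$, where $\bar v$ is the average over all time translations.

By reflection symmetry, $\bar v$ has no spatial components. It is therefore conserved, and $P\bar v$ is $\bar v$ minus its spatial mean. This has bounded block norms.

The current $v'$ has period $m\tau\le1$ and zero time average. Hence $Pv'=v'-\partial^*u$, where the 0-chain $u$ is also periodic with zero time average, and solves $\partial\partial^*u=\partial v'$. The Poincaré inequality in time bounds $u$ by $\partial^*u$ above each site. Test the equation against $\omega^2u$, where $\omega=e^{-b|x-x_0|}$. With norms taken over one period,
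$$|\omega\,\partial^*u|^2\le Cb\,|\omega\,\partial^*u|^2+C|\omega v'|\,|\omega\,\partial^*u| .$$
For a small constant $b$ this gives $|\omega\,\partial^*u|\le C|\omega v'|\le C\eta$. As $x_0$ is arbitrary, $Pv'$ has bounded block norms. ∎

**Proposition D.2.** *For $s=\pm1$ we have $\sup_z|\nu^s(J)|_z\le C$. Moreover,*
$$\int e^{-\Phi^1}\int e^{-\Phi^{-1}}\ \ge\ e^{-C(\eta+1/g)}\Big(\int e^{-\Phi^0}\Big)^2.$$

*Proof.* Call $(k,z)$ *far* if $z$ is more than $100r_{k+1}$ from both sources. The terms $\varphi^s_{k,z}$ that are not far have total sup norm at most $C\eta$.

If $(k,z)$ is far, some lattice path in the time-zero slice joins the sources and avoids $Q(z,2r_{k+1})$. Indeed, either the cube misses this slice, or $L>100r_{k+1}$ and the path can go around it. Let $I_*$ be the unit current along this path. Then $h_{k,z}=f-I_*$ belongs to $\mathcal W$ and equals $f$ on the cube. By the locality statements in Theorems B.2 and C.1,
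$$\varphi^s_{k,z}(J+sf)=\varphi^0_{k,z}(J+sh_{k,z})\qquad(J\in\mathcal J_0).$$
Taylor expansion and (B1) now give, uniformly in $J$,
$$\Phi^s(J+sf)=\Phi^0(J)+s\,\Xi(J)+O(|f|^2+\eta),\qquad\Xi(J)=\langle J,f\rangle-\sum_{\rm far}\partial_{h_{k,z}}\varphi^0_{k,z}(J).$$
By (B1) again, $\Xi$ is $C|f|$-Lipschitz. So (A1), Jensen's inequality and (C1) give
$$\int e^{-\Phi^s}=e^{-s\nu^0(\Xi)+O(\eta+1/g)}\int e^{-\Phi^0}.$$
Multiplying the cases $s=\pm1$ proves the inequality.

The same formulas show that the translate of $\nu^s$ by $-sf$ has a density with respect to $\nu^0$ that is bounded by $C$ in $L^2(\nu^0)$. By the Cauchy–Schwarz inequality and (A1), $|\nu^s(J)-\nu^0(J)-sf|\le C$. Now use Proposition D.1. ∎

### D.2. Proof of Theorem 1

Choose $\eta$ small in terms of $\zeta$, and take $\delta$ from Theorem B.2. Let $C_0$ be the constant in Propositions D.1 and D.2, which depends only on $d$. Take $m$, $g$ and $\epsilon$ from Theorem C.1.

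The hypothesis of Theorem B.2, part 4, then holds in all three sectors. By the choice of $k_*$,
$$Z_s=\mathcal N(1+e_s)\int e^{-\Phi^s},\qquad|e_s|\le\eta .$$
In particular $Z_s>0$. Since $H$ is real and symmetric, transposition gives $Z_1=Z_{-1}$. By Proposition D.2, the Gibbs state of the sector satisfies
$$\langle\cos(\theta_{x_+}-\theta_{x_-})\rangle=\frac{\sqrt{Z_1Z_{-1}}}{Z_0}\ge e^{-C(\eta+1/g)}\ge1-\zeta$$
for large $g$. This proves the thermal statement. Letting $\beta\to\infty$ proves (3), in all $d\ge2$, for the uniform mixture of the ground states of the sector.

To reach each individual ground state, halve $\epsilon$. Put $O=\cos(\theta_{x_+}-\theta_{x_-})$. For sufficiently small $\lambda>0$, the perturbation $V+\lambda O$ still has the original strength, since $O$ comes from a move along a path. Let $\rho$ be the uniform mixture of the ground states of $H+\lambda O$ in the sector. If $\psi$ is any ground state of $H$ in the sector, then
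$$\langle H\rangle_\psi+\lambda\langle O\rangle_\psi\ge\langle H\rangle_\rho+\lambda\langle O\rangle_\rho\ge\langle H\rangle_\psi+\lambda(1-\zeta).$$
Hence $\langle O\rangle_\psi\ge1-\zeta$.

It remains to treat ground states with no constraint on the charge. In any state, $|\langle V\rangle|\le2\epsilon\sum_x(1+\langle n_x^2\rangle^{1/2})$. Compare with a basis state having all $|n_x|\le1$. This shows that unconstrained ground states, and ground states of sectors with $|N|\le L^d$, obey
$$\sum_x\langle n_x^2\rangle\le C_gL^d .\tag{D1}$$
Suppose an unconstrained ground state had charge $N>L^d$. Applying $\prod_xe^{-i\theta_x}$ would lower $\langle H_0\rangle$ by more than $L^d/2g$, while changing $\langle V\rangle$ by at most $C_g\epsilon L^d$. This is impossible for small $\epsilon$. The case $N<-L^d$ is the same. So every ground state is a superposition of sector ground states with $|N|\le L^d$. Since $O$ conserves charge, (3) follows. ∎

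### D.3. Proofs of the corollaries

*Proof of Corollary 2.* Embed each spin in a rotor by $S^3=n$. Then $S^+=\sqrt{S(S+1)}\,e^{i\theta}\chi(n)$, where
$$\chi(n)=\Big(1-\frac{n(n+1)}{S(S+1)}\Big)^{1/2}\quad\text{for }-S\le n<S,$$
and $\chi(n)=0$ otherwise. For all $n$ we have $0\le1-\chi(n)\le(1+|n|)/S$. Extend each $W_F$ by zero to configurations in which some site of $F$ has $|n_x|>S$.

The extended Hamiltonian is $H_0+V$, where $V$ consists of $W$ and the bond terms
$$\tfrac g2\,e^{i(\theta_x-\theta_y)}\big[1-\chi(n_x)\chi(n_y-1)\big]+\text{h.c.}$$
Writing $1-\chi\chi'=(1-\chi)+\chi(1-\chi')$ splits each bond term into two moves with $w_\alpha\le Cg/S$. Each $W_F$ splits into boundedly many moves, with $w_\alpha\le\epsilon'$ and $|j_\alpha|_1$ bounded in terms of $S$ and $q$. So Theorem 1 applies with $\zeta=\frac14$, once $S$ is large and then $\epsilon'$ is small.

For $|k|>S$, the projection onto $n_x=k$ commutes with the extended Hamiltonian. A ground state in its range would have $\langle\cos(\theta_x-\theta_y)\rangle=0$ for $y\ne x$, contradicting (3). So the ground states of the extended Hamiltonian are exactly those of $H_S+W$.

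Finally, by (D1), the average over $x,y$ of
$$\big|\langle S_x^+S_y^-\rangle/(S(S+1))-\langle e^{i(\theta_x-\theta_y)}\rangle\big|$$
is at most $C_g/S$. Together with (3), this proves the claim for large $S$. ∎

*Proof of Corollary 3.* We use the standard double-commutator argument; see [22]. Let $\psi$ be a normalized ground state of charge $N$, and let $M=\sum_xe^{i\theta_x}$. By (3), $\|M\psi\|^2=\|M^\dagger\psi\|^2\ge L^{2d}/2$. The variational principle gives
$$\|M\psi\|^2\,(E_{N+1}+E_{N-1}-2E_N)\le\langle\psi|[M^\dagger,[H,M]]|\psi\rangle .$$
On the right, $H_0$ contributes $L^d/g$. A move contributes at most $C|F_\alpha|^2w_\alpha(1+\langle n_{x_\alpha}^2\rangle^{1/2})$. By (2) and (D1), the total is at most $C_gL^d$. ∎
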